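\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage[margin=1.3in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemm}[prop]{Lemma}
\DeclareMathOperator{\sech}{sech}

\title{Capillary minimal annuli spanning a convex curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We count the minimal annuli in \(\mathbb R^3_+\) that span a horizontal
convex curve and meet the boundary plane at a constant angle.
For every angle there are exactly two below a critical height, one at
that height, and none above it. When there are two, one is strictly
stable and the other has Morse index one. The same count holds for
connected solutions of the interior Bernoulli problem for the
\(p\)-Laplacian in a convex planar domain, for every \(1<p<\infty\).
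\end{abstract}
\maketitle

\section{Introduction}

Fix a bounded convex domain \(\Omega\subset\mathbb R^2\) whose boundary is
smooth and positively curved, an angle \(\theta\in(0,\pi)\), and a height
\(T>0\). Put \(\Gamma_T=\partial\Omega\times\{T\}\).
A \emph{capillary annulus spanning \(\Gamma_T\)} is a smooth minimal
immersion \(X:M\to\mathbb R^3\) of a compact annulus with the following
properties. One boundary circle is mapped diffeomorphically onto
\(\Gamma_T\). The other, denoted by \(\partial_0M\), is mapped into
\(\{x_3=0\}\), and
\[
 \nu_3=\cos\theta\quad\text{on }\partial_0M.
\]
Here \(\nu\) is the unit normal whose horizontal part points out of
\(\Omega\) along \(\Gamma_T\). Immersions that differ by a
reparametrization are identified. For functions \(f\) vanishing on
\(\Gamma_T\), the second variation of the capillary energy is
\[
 Q(f)=\int_M\bigl(|\nabla f|^2-|A|^2f^2\bigr)
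      -\cot\theta\int_{\partial_0M}A(\mu,\mu)f^2,
\]
where \(A(U,V)=\langle D_U\nu,V\rangle\) and \(\mu\) is the unit conormal.
Morse index and nullity refer to this form.

\begin{theo}\label{capillary}
There is a number \(T_*=T_*(\Omega,\theta)\in(0,\infty)\) with the
following properties.
\begin{enumerate}
\item If \(T<T_*\), exactly two capillary annuli span \(\Gamma_T\).
They are nested and meet only along \(\Gamma_T\). The outer one is
strictly stable. The inner one has index one and nullity zero.
\item If \(T=T_*\), exactly one capillary annulus spans \(\Gamma_T\).
It has index zero and nullity one.
\item If \(T>T_*\), no capillary annulus spans \(\Gamma_T\).
\end{enumerate}
All these annuli are embedded and have strictly convex horizontal sections.
\end{theo}

The second result concerns the interior Bernoulli problem. Given
\(1<p<\infty\) and \(\lambda>0\), one looks for a compact set
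\(K\subset\Omega\) and a function
\(u\in C^1(\overline{\Omega\setminus K})\) such that
\begin{equation}\label{bernoulli}
 \begin{cases}
 \operatorname{div}(|\nabla u|^{p-2}\nabla u)=0
     &\text{in }\Omega\setminus K,\\
 u=1&\text{on }\partial\Omega,\\
 u=0,\quad|\nabla u|=\lambda&\text{on }\partial K.
 \end{cases}
\end{equation}
We call a solution \emph{connected} if \(K\) is bounded by one smooth
Jordan curve.

\begin{theo}\label{plaplace}
There is a number \(\Lambda=\Lambda(\Omega,p)\in(0,\infty)\) such that
\eqref{bernoulli} has exactly two connected solutions if
\(\lambda>\Lambda\), exactly one if \(\lambda=\Lambda\), and none if
\(\lambda<\Lambda\). The sets \(K\) are strictly convex. When there are
two, one lies in the interior of the other.
\end{theo}

Shiffman~\cite{Sh56} proved that a minimal annulus bounded by convex
curves in two parallel planes has convex sections.
Meeks--White~\cite{MW91} proved that such a pair of curves bounds at most
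two minimal annuli, and determined their indices. For \(\theta=\pi/2\),
reflection in \(\{x_3=0\}\) places our problem in their setting. For other
angles the reflected surface has a crease, and we know of no earlier count.

For \(p=2\), Flucher--Rumpf~\cite{FR97} conjectured that the two branches
of solutions of \eqref{bernoulli} found in a disk persist in convex
domains. Henrot--Shahgholian~\cite{HS00} showed, for every \(p\), that a
convex solution exists precisely when \(\lambda\) is at least a critical
constant. Uniqueness at that constant is due to
Cardaliaguet--Tahraoui~\cite{CT02} for \(p=2\) and to
Bianchini--Salani~\cite{BS09} in general. Henrot--Onodera~\cite{HO21}
constructed local families on the unstable branch for \(p=2\).
These results do not bound the number of unstable solutions.
Our theorems concern only the annular topological type, and the method
is two-dimensional.

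Both problems reduce to one Monge--Amp\`ere equation. Let
\(k(\varphi)\), \(\varphi\in S^1=\mathbb R/2\pi\mathbb Z\), be the support
function of \(\Omega\). Given \(y_0\in\mathbb R\) and a smooth positive
function \(\gamma\) on \(\mathbb R\), consider smooth functions \(h\) on
\(S^1\times[0,T]\) satisfying
\begin{equation}\label{MA}
 \begin{gathered}
 b:=h_{\varphi\varphi}+h>0,\qquad
 b\,h_{tt}-h_{t\varphi}^2=\gamma(h_t),\\
 h_t(\cdot,0)=y_0,\qquad h(\cdot,T)=k.
 \end{gathered}
\end{equation}
The upper bound on the number of solutions needs no further assumption
on \(\gamma\).

\begin{theo}\label{general}
Problem \eqref{MA} has at most two solutions. If it has two, they can be
labeled so that \(h_1>h_2\) on \(S^1\times[0,T)\).
\end{theo}

\medskip
\noindent\textbf{Strategy and proof outline.}
For Theorem~\ref{general}, we take the Legendre transform of \(h\) in
\(t\). The equation becomes linear, the free boundary becomes a fixed
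circle, and the prescribed curve becomes an obstacle. The use of obstacle
problems in the hodograph plane goes back to
Brezis--Stampacchia~\cite{BS76}. The linear operator is the same for all
solutions, and its quadratic form is positive on a hyperplane. Two
unordered solutions would give a two-dimensional space on which the form
is nonpositive. Of two ordered solutions, one is stable and the other is
unstable, which rules out a third.

For Theorems~\ref{capillary} and~\ref{plaplace}, Green's formula showsthat a solution can be degenerate only at the largest admissible height.
Compactness then makes the set of solutions a covering of the interval of
smaller heights, and the fold at the top shows that it has two sheets.
This way of counting follows~\cite{MW91}; see also Lu~\cite{Lu26} for a
covering argument for complete capillary hypersurfaces of index one.

\medskip
\noindent\textbf{Organization of this paper.}
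Section~\ref{sec:prelim} reduces both problems to \eqref{MA} and
introduces the obstacle problem. Theorem~\ref{general} is proved in
Section~\ref{sec:order}. Section~\ref{sec:compact} contains the a priori
estimates, and Section~\ref{sec:count} completes the proofs of
Theorems~\ref{capillary} and~\ref{plaplace}.

\section{Preliminaries}\label{sec:prelim}

Write \(e=(\cos\varphi,\sin\varphi)\), and let \(\beta=k''+k>0\) be the
radius of curvature of \(\partial\Omega\). If \(b>0\), then
\(h(\cdot,t)\) is the support function of a strictly convex curve.
These curves sweep out the embedded annulus
\begin{equation}\label{param}
 X(\varphi,t)=(he+h_\varphi e',\,t),\qquad
 \nu=\frac{(e,-h_t)}{\sqrt{1+h_t^2}}.
\end{equation}
A solution of \eqref{MA} has \(h_{tt}>0\), so only the values of
\(\gamma\) on \([y_0,\infty)\) matter.

\begin{lemm}\label{red-cap}
Formula \eqref{param} is a bijection between the capillary annuli
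spanning \(\Gamma_T\) and the solutions of \eqref{MA} with
\begin{equation}\label{case-cap}
 \gamma(y)=1+y^2,\qquad y_0=-\cot\theta.
\end{equation}
\end{lemm}
\begin{proof}
A capillary annulus is conformally a flat cylinder. The harmonic function
\(x_3\) is constant on each boundary circle, so it is linear on this
cylinder. Thus there are conformal coordinates
\((s,t)\in(\mathbb R/\Phi\mathbb Z)\times[0,T]\), \(\Phi>0\), with
\(t=x_3\). In particular, \(\nu\) is nowhere vertical, and we may write
\[
 \nu=(e(\varphi)\sech\sigma,\,-\tanh\sigma).
\]
Since \(|\nabla x_3|=\sech\sigma\), the metric is
\(\cosh^2\sigma\,(ds^2+dt^2)\). Conformality of the Gauss map makes
\(\varphi\) and \(\pm\sigma\) conjugate harmonic functions.

Orient \(s\) so that \(\varphi_s>0\) at \(t=T\). At \(t=0\) the function
\(\sigma\) is constant, so \(\varphi_t=0\) and \((\varphi_s)_t=0\).
The maximum principle and Hopf's lemma give \(\varphi_s>0\) on all of
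\(M\). Every horizontal section therefore has positive curvature and
total turning \(2\pi\). Hence \(M\) has the form \eqref{param}, with
\(b>0\) and \(h_t=\sinh\sigma\).

For \eqref{param} we have \(|X_\varphi|^2=b^2\) and
\(|X_t|^2=1+h_t^2+h_{t\varphi}^2\). The inner products of
\(X_{\varphi\varphi}\), \(X_{\varphi t}\), \(X_{tt}\) with \((e,-h_t)\)
are \(-b\), \(0\), \(h_{tt}\). Minimality is thus equivalent to
\(bh_{tt}=1+h_t^2+h_{t\varphi}^2\). The angle condition reads
\(h_t(\cdot,0)=-\cot\theta\).
\end{proof}

\begin{lemm}\label{red-p}
Connected solutions of \eqref{bernoulli} correspond bijectively to
solutions of \eqref{MA} with
\begin{equation}\label{case-p}
 \gamma(y)=\frac{y^2}{p-1}\quad(y\ge1),\qquad y_0=1,
\end{equation}
and \(T=1/\lambda\). Here \(h(\cdot,t)\) is the support function of the
curve \(\{Tu=t\}\).
\end{lemm}
\begin{proof}
By Hopf's lemma, \(\nabla u\ne0\) on \(\partial\Omega\), so \(u\) is
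smooth near both boundary curves. Where \(\nabla u\ne0\), put
\(n=\nabla u/|\nabla u|\) and \(\kappa=\operatorname{div}n\).
The equation becomes
\begin{equation}\label{level}
 (p-1)\,\partial_n|\nabla u|+\kappa|\nabla u|=0.
\end{equation}
On the same set, \(|\nabla u|^2\) is a subsolution of the linearized
equation. On \(\partial\Omega\), \eqref{level} shows that
\(|\nabla u|\) increases inward. By the strong maximum principle, it
attains its maximum only on \(\partial K\). Hopf's lemma and
\eqref{level} then give \(\kappa>0\) on \(\partial K\).

Thus \(\Omega\setminus K\) is a convex ring. By Lewis~\cite{Le77}, the
\(p\)-capacitary potential of a convex ring has no critical points, and
its interior level curves are convex with positive curvature.
So \(h\) is smooth and \(b>0\). For \(U=Tu\), differentiation of
\(U(he+h_\varphi e')=t\) gives
\[
 |\nabla U|=\frac1{h_t},\qquad \kappa=\frac1b,\qquad
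 \partial_n=\frac1{h_t}\Bigl(\partial_t
      -\frac{h_{t\varphi}}b\,\partial_\varphi\Bigr).
\]
Substitution in \eqref{level} gives \eqref{MA}. Conversely, a solution of
\eqref{MA} has \(h_t\ge1\). Its curves foliate a ring, and the same
formulas produce a solution of \eqref{bernoulli}.
\end{proof}

We now allow any \(\gamma\). Define
\[
 \mathcal L=\gamma(y)\,\partial_y^2-y\,\partial_y+\partial_\varphi^2+1.
\]
For any \(h\) with \(h_{tt}>0\), use \(\varphi\) and \(y=h_t\) as
coordinates, and put \(H=h-ty\). Then
\[
 H_y=-t,\qquad H_\varphi=h_\varphi,\qquad H_{yy}=-\frac1{h_{tt}},\qquad
 H_{\varphi\varphi}=h_{\varphi\varphi}-\frac{h_{t\varphi}^2}{h_{tt}},
\]
and therefore
\begin{equation}\label{legendre}
 \mathcal LH=\frac{bh_{tt}-h_{t\varphi}^2-\gamma(h_t)}{h_{tt}}.
\end{equation}
The first variation of \(H\) at fixed \(y\) equals that of \(h\) at fixed
\(t\). Hence, at a solution, the linearization of the equation in
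\eqref{MA} is \(h_{tt}\mathcal L\) in these coordinates.

Let \(h\) solve \eqref{MA}, and set
\[
 Y=h_t(\cdot,T),\qquad Z=S^1\times[y_0,\infty),\qquad
 D=\{(\varphi,y)\in Z:y<Y(\varphi)\}.
\]
Extend \(H\) by \(k-Ty\) on \(Z\setminus D\). Values and gradients agree
along the graph of \(Y\), so \(H\in C^{1,1}_{\mathrm{loc}}(Z)\), and
\begin{equation}\label{obstacle}
 \mathcal LH=\beta\,\mathbf 1_{Z\setminus D},\qquad
 H_y(\cdot,y_0)=0,\qquad H\le k-Ty.
\end{equation}
Since \(H_y>-T\) in \(D\), the last inequality is strict exactly on
\(D\). We recover \(h\) from
\begin{equation}\label{inverse}
 h(\varphi,t)=\max_{y\ge y_0}\bigl(H(\varphi,y)+ty\bigr),
\end{equation}
where the maximum is attained at \(y=h_t\).

Choose \(a(y)>0\) with \(a'=-ya/\gamma\), and put \(m=a/\gamma\). Then
\[
 m\mathcal L\psi=(a\psi_y)_y+m(\psi_{\varphi\varphi}+\psi).
\]
For Lipschitz functions of bounded support in \(Z\), define
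\[
 \mathcal Q(\psi)=\int_Z\bigl(a\psi_y^2+m\psi_\varphi^2-m\psi^2\bigr)
 \,d\varphi\,dy.
\]
Let \(\mu_1<\mu_2\le\cdots\) be the eigenvalues of \(-\mathcal L\) on
\(D\), with the Neumann condition at \(y=y_0\) and the Dirichlet
condition at \(y=Y\). We call \(h\) \emph{degenerate} if one of them is
zero.

In the case \eqref{case-cap}, these eigenvalues determine the index and
nullity of \(M\). Indeed, take \(a=(1+y^2)^{-1/2}\). In the conformal
coordinates \((\varphi,\sigma)\), where \(y=\sinh\sigma\) and
\(y_0=\sinh\sigma_0\),
\[
 Q(f)=\int\bigl(f_\sigma^2+f_\varphi^2-2f^2\sech^2\sigma\bigr)
 \,d\varphi\,d\sigma+\cos\theta\int_{\sigma=\sigma_0}f^2\,d\varphi.
\]
Here we used \(A(\mu,\mu)=-\sin\theta/b\) on \(\partial_0M\).
The function \(R=\sech\sigma\) satisfies \(R''=R-2R^3\), and
\(R'/R=\cos\theta\) at \(\sigma_0\). One integration by parts gives
\begin{equation}\label{forms}
 Q(R\psi)=\int R^2\bigl(\psi_\sigma^2+\psi_\varphi^2-\psi^2\bigr)
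 \,d\varphi\,d\sigma=\mathcal Q(\psi).
\end{equation}

\section{The index bound and ordering of solutions}\label{sec:order}

\begin{lemm}\label{index}
Every two-dimensional space of Lipschitz functions of bounded support in
\(Z\) contains a function \(\psi\) with \(\mathcal Q(\psi)>0\).
In particular, \(\mu_2>0\) for every solution of \eqref{MA}.
\end{lemm}
\begin{proof}
Write \(\psi=g(y)+\psi^\perp\), where \(g\) is the mean of \(\psi\) in
\(\varphi\). The space contains some \(\psi\ne0\) with
\(g(\max\{y_0,0\})=0\). Wirtinger's inequality gives
\[
 \mathcal Q(\psi)\ge\int_Za\,(\psi^\perp_y)^2
     +2\pi\int_{y_0}^\infty\bigl(a(g')^2-mg^2\bigr)\,dy.
\]
For \(y\ne0\), the identity \(a'=-ym\) yields
\[
 a(g')^2-mg^2=a\Bigl(g'-\frac gy\Bigr)^2+\Bigl(\frac{ag^2}y\Bigr)'.
\]
If \(y_0\le0\), then \(g(0)=0\), so \(g/y\) is bounded and \(g^2/y\to0\)
at zero. The last term therefore integrates to zero when \(y_0\ge0\), and
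to \(a(y_0)g(y_0)^2/|y_0|\) when \(y_0<0\). Thus \(\mathcal Q(\psi)\ge0\).

Suppose that equality holds. Then \(\psi^\perp_y=0\), and \(g\) is a
multiple of \(y\) on each side of zero. Bounded support gives
\(\psi^\perp=0\), and \(g=0\) for \(y>0\). If \(y_0<0\), the boundary term
gives \(g(y_0)=0\), so \(g=0\) for \(y<0\) as well. This contradicts
\(\psi\ne0\).

For the last assertion, extend the first two eigenfunctions by zero.
\end{proof}

Let \(\psi\) be the first eigenfunction on \(D\), chosen nonnegative.
By Hopf's lemma, \(\psi>0\) on \(D\), including at \(y=y_0\), and
\[
 \omega(\varphi):=-\bigl(a+m(Y')^2\bigr)\psi_y\big|_{y=Y(\varphi)}>0.
\]
For \(W\in C^{1,1}(\overline D)\), Green's formula reads
\begin{equation}\label{green}
 \int_Dm\psi\,(\mathcal L+\mu_1)W
 =\int_{S^1}W(\cdot,Y)\,\omega
  -a(y_0)\int_{S^1}(\psi W_y)(\cdot,y_0).
\end{equation}

\begin{prop}\label{order}
Two distinct solutions of \eqref{MA} can be labeled so that
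\[
 h_1>h_2\quad\text{on }S^1\times[0,T),\qquad
 \mu_1(h_1)>0>\mu_1(h_2).
\]
\end{prop}
\begin{proof}
The function \(w=H_1-H_2\) is nonzero and has bounded support.
By \eqref{obstacle},
\[
 \mathcal Lw=\beta(\mathbf 1_{D_2}-\mathbf 1_{D_1}),\qquad
 w_y(\cdot,y_0)=0.
\]
A point with \(w>0\) has \(H_2<k-Ty\), so it lies in \(D_2\).
Likewise, a point with \(w<0\) lies in \(D_1\). Hence
\(w\mathcal Lw\ge0\). Testing with the positive and negative parts of
\(w\) gives
\[
 \mathcal Q(w^+)\le0,\qquad \mathcal Q(w^-)\le0.
\]
These two functions are \(\mathcal Q\)-orthogonal. By Lemma~\ref{index},
one of them vanishes. Choose the labels so that \(w\ge0\). Then
\(D_1\subset D_2\).

On \(D_1\) we have \(\mathcal Lw=0\). If \(w\) vanished identically
there, \(H_2\) would equal \(k-Ty\) on the graph of \(Y_1\). This would
give \(D_2=D_1\) and \(w\equiv0\). The strong maximum principle and Hopf's
lemma therefore give \(w>0\) on \(D_1\). On \(D_2\setminus D_1\) we have
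\(w=k-Ty-H_2>0\). Thus \(w>0\) on \(D_2\), and \eqref{inverse} gives
\(h_1>h_2\) for \(t<T\).

Since \(w\) and its gradient vanish on the graph of \(Y_2\), Hopf's lemma
excludes \(D_1=D_2\). Consequently,
\[
 \mathcal Q(w)=-\int_{D_2\setminus D_1}m\beta w<0,
\]
so \(\mu_1(h_2)<0\). Finally, \eqref{green} on \(D_1\) gives
\[
 \mu_1(h_1)\int_{D_1}m\psi w=\int_{S^1}w(\cdot,Y_1)\,\omega>0.
 \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}]
By Proposition~\ref{order}, three distinct solutions would be totally
ordered. The middle one would have both \(\mu_1<0\) and \(\mu_1>0\).
\end{proof}

By Lemma~\ref{index}, a solution is degenerate exactly when \(\mu_1=0\).
In that case \eqref{green} with \(W=y\) gives \(\int Y\omega>0\), because
\(\mathcal Ly=0\). We then normalize \(\psi\) by
\[
 \int_{S^1}Y\omega=1.
\]

\begin{lemm}\label{extremal}
Let \(h\) be a degenerate solution with data \((k,T)\). Every solution
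\(\tilde h\) with data \((\tilde k,\tilde T)\), and the same \(\gamma\)
and \(y_0\), satisfies
\begin{equation}\label{support}
 \tilde T-T\le\int_{S^1}(\tilde k-k)\,\omega.
\end{equation}
Moreover, \(h\) is the only solution with data \((k,T)\).
\end{lemm}
\begin{proof}
Let \(W=\tilde H-H\). By \eqref{obstacle}, \(\mathcal LW\ge0\) on \(D\)
and \(W_y(\cdot,y_0)=0\), while
\[
 W(\cdot,Y)\le\tilde k-k-(\tilde T-T)Y.
\]
Now \eqref{green} gives \eqref{support}. Uniqueness follows from
Proposition~\ref{order}, since \(\mu_1(h)=0\).
\end{proof}

\section{Compactness}\label{sec:compact}

In this section we assume \eqref{case-cap} or \eqref{case-p}.
Fix \(T_0>0\). Let \(k\) range over a family that is bounded in every
\(C^j\) and has \(\beta\ge\beta_0>0\). Constants may depend on this
family, on \(T_0\), and on \(\theta\) or \(p\).

\begin{lemm}\label{slope}
For solutions of \eqref{MA} with \(T\ge T_0\), we have \(T\le C\) and
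\(\|Y\|_{C^j}\le C_j\) for every \(j\).
\end{lemm}
\begin{proof}
Assume first \eqref{case-cap}, and use the coordinates \((s,t)\) of
Lemma~\ref{red-cap}. Since \(\varphi_s>0\) and \(h_{tt}>0\), the map
\((s,t)\mapsto(\varphi,\sigma)\) preserves orientation. Hence
\(\sigma_t=\varphi_s\), and
\begin{equation}\label{neumann}
 \Delta\sigma=0,\qquad \sigma=\sigma_0\quad(t=0),\qquad
 \sigma_t=\varphi_s=\frac{\cosh\sigma}{\beta(\varphi)}\quad(t=T).
\end{equation}
The mean of \(\sigma(\cdot,T)\) is \(\sigma_0+\ell\), where
\(\ell=2\pi T/\Phi\). Jensen's inequality gives
\(|\partial\Omega|\ge\Phi\cosh(\sigma_0+\ell)\), that is,
\[
 2\pi T\le\frac{|\partial\Omega|\,\ell}{\cosh(\sigma_0+\ell)}.
\]
Thus \(T\), \(\ell\), and \(\Phi\) stay in a compact subset of
\((0,\infty)\). Since \(h(\cdot,0)\le k-y_0T\), both boundary curves are
convex curves in a fixed ball. The identity
\(2|M|=\int_{\partial M}\langle X,\mu\rangle\) then gives
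\begin{equation}\label{area}
 \int e^{2\sigma}\,ds\,dt\le4|M|\le C.
\end{equation}

Let \(G\ge0\) be the Green function of the flat cylinder, with the
Dirichlet condition at \(t=0\) and the Neumann condition at \(t=T\).
For \(z'\) on the circle \(\{t=T\}\), we have
\(|G(z,z')+\pi^{-1}\log d(z,z')|\le C\). Moreover,
\begin{equation}\label{potential}
 \sigma(z)=\sigma_0+\int_{\{t=T\}}G(z,z')\,d\varphi(z'),
\end{equation}
where \(d\varphi=\varphi_s\,ds\) is a positive measure of mass \(2\pi\).

We claim that there are uniform \(r,\delta>0\) such that every arc of
length \(r\) has mass at most \(\pi-\delta\). If an arc of length \(r\)
centered at \(z_0\) has larger mass, \eqref{potential} gives
\[
 e^{2\sigma(z)}\ge c\,\bigl(r+d(z,z_0)\bigr)^{-2+2\delta/\pi}
\]
on a half-disk of fixed radius about \(z_0\), with \(c\) independent of
\(r\) and \(\delta\). For small \(r\) and \(\delta\) this contradicts
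\eqref{area}, which proves the claim.

We now argue as in Brezis--Merle~\cite{BM91}. Choose \(q>1\) with
\(\alpha:=q(\pi-\delta)/\pi<1\). For \(s\) in the middle third of an arc
\(I\) of length \(r\), \eqref{potential} and Jensen's inequality give
\[
 e^{q\sigma(s,T)}\le
 C\Bigl(\int_Id\varphi\Bigr)^{-1}\int_I|s-s'|^{-\alpha}\,d\varphi(s').
\]
Integrate in \(s\), and use \(\sigma\ge\sigma_0\) and \eqref{neumann}.
This bounds \(\varphi_s(\cdot,T)\) in \(L^q\). H\"older's inequality in
\eqref{potential} bounds \(\sigma\), and hence \(\varphi_s(\cdot,T)\), in
\(L^\infty\). Then \eqref{potential} gives a H\"older bound for
\(\sigma\), and Schauder estimates for \eqref{neumann} bound all
derivatives. Since \(\varphi_s\ge1/\max\beta\) at \(t=T\), the function
\(Y=\sinh\sigma\) has bounded derivatives in \(\varphi\).

Assume next \eqref{case-p}. Extend \(U=Tu\) by zero to \(K\).
Since \(h_t\ge1\), the function \(U\) is \(1\)-Lipschitz, so
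\(T\le\operatorname{dist}(K,\partial\Omega)\le C\).
Let \(B\) be a closed disk of radius \(T_0/2\) centered at a point of
\(K\). Then \(U\le T/2\) on \(B\), and
\(\operatorname{dist}(B,\partial\Omega)\ge T_0/2\).
Let \(V\) be \(p\)-harmonic in \(\Omega\setminus B\), with \(V=0\) on
\(\partial B\) and \(V=1\) on \(\partial\Omega\). Comparison on
\(\Omega\setminus(K\cup B)\) gives \(U\le T(1+V)/2\). Therefore
\[
 \frac1Y=|\nabla U|\ge\frac{T_0}2|\nabla V|\ge c
 \quad\text{on }\partial\Omega,
\]
by Harnack's inequality and Hopf's lemma for \(1-V\).
As \(h_{tt}>0\), we obtain \(c\le|\nabla U|\le1\) throughout the ring.
Thus the equation for \(U\) is uniformly elliptic in the collar of
\(\partial\Omega\) of width \(T_0\). Boundary gradient H\"older and
Schauder estimates \cite[Chapters 13 and 6]{GT} bound all derivatives of
\(U\) on \(\partial\Omega\), and hence those of \(Y\).
\end{proof}

\begin{prop}\label{compact}
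Every sequence of solutions of \eqref{MA} with \(T\ge T_0\) has a
subsequence that converges smoothly to a solution.
\end{prop}
\begin{proof}
Put \(P=-a\gamma H_{yy}=a\gamma/h_{tt}\) on \(\overline D\).
Differentiating \(\mathcal LH=0\) in \(y\) gives
\(P_y/a=H_{y\varphi\varphi}\). Consequently,
\[
 \Bigl(\frac{P_y}a\Bigr)_y+\frac{P_{\varphi\varphi}}{a\gamma}=0,
 \qquad P_y(\cdot,y_0)=0.
\]
The extrema of \(P\) are therefore attained on the graph of \(Y\).
There \(h_{tt}=(\gamma(Y)+(Y')^2)/\beta\), so Lemma~\ref{slope} gives
\[
 c\le h_{tt}\le C\quad\text{on }S^1\times[0,T].
\]
In particular, \(Y-y_0\ge cT_0\), and the domains \(D\) are uniformly
smooth. Since \(|H_y|\le T\), the function \(H\) is bounded on \(D\).
It solves \(\mathcal LH=0\) with \(H_y=0\) at \(y=y_0\) and \(H=k-TY\) at
\(y=Y\). Linear Schauder estimates bound all its derivatives.
Because \(H_{yy}\le-c\), the inverse Legendre transform \(h\) is also
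bounded in every \(C^j\). Finally, \(b\ge\gamma/h_{tt}\ge c\), so the
condition \(b>0\) survives in the limit.
\end{proof}

\section{The exact number of solutions}\label{sec:count}

\begin{lemm}\label{local}
Let \((k_\tau,T_\tau)\) be a smooth one-parameter family of data, and let
\(h\) be a solution for \(\tau=\tau_0\).
\begin{enumerate}
\item If \(h\) is nondegenerate, the solutions near \((\tau_0,h)\) form a
smooth graph over an open interval containing \(\tau_0\).
\item If \(h\) is degenerate and \(\dot T\ne\int\dot k\,\omega\) at
\(\tau_0\), the solutions near \((\tau_0,h)\) form a smooth embedded
open arc.
\end{enumerate}
\end{lemm}
\begin{proof}
Rescale \([0,T_\tau]\) to \([0,1]\). The equation and the two boundary
conditions define a smooth map
\[
 \mathcal F:(\tau_0-\epsilon,\tau_0+\epsilon)\times C^{2,1/2}
 \longrightarrow C^{0,1/2}\times C^{1,1/2}(S^1)\times C^{2,1/2}(S^1).
\]
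Its zeros near \((\tau_0,h)\) have \(b>0\) and are smooth by elliptic
regularity. The partial derivative \(D_h\mathcal F\) is an elliptic
problem with an oblique condition on one boundary circle and a Dirichlet
condition on the other. It is Fredholm of index zero.
By \eqref{legendre}, its kernel is the zero eigenspace of \(\mathcal L\)
on \(D\). The implicit function theorem gives (1).

In case (2), the kernel and cokernel are one-dimensional. Suppose that
\(\partial_\tau\mathcal F\) lies in the range of \(D_h\mathcal F\).
Undoing the rescaling, we obtain a solution \(\eta\) of the linearized
equation with
\[
 \eta_t(\cdot,0)=0,\qquad \eta(\cdot,T)=\dot k-\dot TY.
\]
In the coordinates \((\varphi,y)\), this means \(\mathcal L\eta=0\) and
\(\eta_y(\cdot,y_0)=0\). Then \eqref{green} gives
\(\dot T=\int\dot k\,\omega\), contrary to assumption. Thus the full
derivative of \(\mathcal F\) is onto, with one-dimensional kernel.
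\end{proof}

\begin{proof}[Proof of Theorems~\ref{capillary} and~\ref{plaplace}]
Assume \eqref{case-cap} or \eqref{case-p}. We first show that \eqref{MA}
is solvable for some height. Place the origin in \(\Omega\), choose
\(0<\rho<\min k\), and put
\[
 k_\tau=(1-\tau)\rho+\tau k,\qquad 0\le\tau\le1.
\]
The problem \(rr''=\gamma(r')\), \(r(0)=1\), \(r'(0)=y_0\), has a positive
solution on a short interval. After a dilation, it solves \eqref{MA} with
data \((\rho,T_0)\) for some \(T_0>0\).

By Proposition~\ref{compact}, there is a largest \(\tau_0\in[0,1]\) for
which the data \((k_{\tau_0},T_0)\) admit a solution \(h\). Suppose that
\(\tau_0<1\). By Lemma~\ref{local}(1), \(h\) is degenerate. Since
\(\dot k=k-\rho>0\), Lemma~\ref{local}(2) gives an arc of solutions of
height \(T_0\) through \((\tau_0,h)\). By Lemma~\ref{extremal}, every other
point of this arc has \(\tau>\tau_0\). This contradiction shows that
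\(\tau_0=1\).

Now fix \(k\). By Lemma~\ref{slope} and Proposition~\ref{compact}, there
is a largest height \(T_*\) that admits a solution \(h_*\).
Lemma~\ref{local}(1) shows that \(h_*\) is degenerate. By
Lemma~\ref{extremal}, it is the only solution of height \(T_*\).
The same lemma, applied with \(\tilde h=h_*\), shows that no solution of
smaller height is degenerate.

Let \(\mathcal S\) be the set of solutions with \(T<T_*\), with the
\(C^{2,1/2}\) topology. By Lemma~\ref{local}(1) and
Proposition~\ref{compact}, the height
\[
 T:\mathcal S\longrightarrow(0,T_*)
\]
is a proper local homeomorphism. All its fibers therefore have the same
cardinality, which is at most two by Theorem~\ref{general}.
Lemma~\ref{local}(2), with \(T\) as the parameter, gives an arc of
solutions through \(h_*\). Both halves of the arc have \(T<T_*\), so each
takes every height slightly below \(T_*\). Hence
\[
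 \#\{\text{solutions of \eqref{MA}}\}=
 \begin{cases}
 2,&0<T<T_*,\\
 1,&T=T_*,\\
 0,&T>T_*.
 \end{cases}
\]

For \(T<T_*\), Proposition~\ref{order} and Lemma~\ref{index} give
\(h_1>h_2\) for \(t<T\), together with
\[
 \mu_1(h_1)>0,\qquad \mu_1(h_2)<0<\mu_2(h_2).
\]
At the critical height, \(\mu_1(h_*)=0<\mu_2(h_*)\).
Lemma~\ref{red-cap} and \eqref{forms} turn these statements into
Theorem~\ref{capillary}. Lemma~\ref{red-p} gives Theorem~\ref{plaplace},
with \(\Lambda=1/T_*\).
\end{proof}

\end{document}
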